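\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\M{\mathbf{M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\sg}{sg}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Optimal Homologous Chains, Plateau's Problem,\\
and Approximation Schemes in Every Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  A least-area chain homologous to a given chain in $\R^d$ can be found by
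  linear programming if the codimension is one and the coefficients are
  integers. We show that both restrictions can be removed at the price of an
  arbitrarily small relative error. Our main result is the following
  (Theorem~\ref{thm:main}):
  \begin{quote}
    \emph{Fix $1\le p<d$ and a finite coefficient group, such as $\Z_2$.
    Given a $p$-chain in the cubical grid $[0,n]^d$, a homologous chain whose
    expected area is at most $1+o(1)$ times the minimum can be computed in
    time $n^{d+o(1)}$.}
  \end{quote}
  The running time is almost linear in the size of the complex. The method
  also handles Euclidean area, and gives a polynomial time approximation
  scheme for Plateau's problem modulo $q$ in every fixed dimension and
  codimension. For integer coefficients, and for arbitrary weights of bounded
  ratio, we obtain quasi-polynomial time approximation schemes. Exact
  optimization on the unweighted grid is shown to be NP-hard over $\Z$ for
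  $2\le p\le d-2$ and over $\Z_2$ for $2\le p\le d-1$. These results carry the
  approximation theory of Arora and Mitchell from curves to surfaces of all
  dimensions.
\end{abstract}

\section{Introduction}

The optimal homologous chain problem asks for the lightest chain that differs
from a given $p$-chain by a boundary. In a contractible space this is the
lightest chain with a prescribed boundary, so the problem is a discrete form
of Plateau's problem. Over $\Z_2$ it also describes minimum-weight decoding of
toric codes.

Dey, Hirani and Krishnamoorthy~\cite{DHK} proved that a boundary matrix is
totally unimodular exactly when the complex has no relative torsion. In that
case linear programming solves the problem over $\Z$. Their theorem covers
chains of codimension one in $\R^d$, a case also treated by
Sullivan~\cite{Sullivan}. It does not apply to $\Z_2$ coefficients. Nor does it
extend to surfaces in $\R^4$, where an example of L.~C.~Young~\cite{LCYoung}
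shows that real chains can be lighter than integral ones.

For general complexes the known results are largely negative. The problem is
NP-hard over $\Z$~\cite{DH}, and over $\Z_2$ it is NP-hard to approximate
within any constant~\cite{CF}. Borradaile, Maxwell and Nayyeri~\cite{BMN} gave
an $O(\sqrt{\log n})$-approximation over $\Z_2$ in codimension one. They also
showed that the version with prescribed boundary is APX-hard for
$2$-complexes embedded in $\R^3$. These reductions encode the instance in the
topology of the complex. They leave open the setting of Plateau's problem, in
which the ambient space is Euclidean and only the boundary is complicated.
Duivenvoorden, Breuckmann and Terhal~\cite{DBT} ask about the complexity of
this problem for surfaces in the cubical lattice of dimension $d\ge3$.

For $p=1$ the Euclidean setting is well understood. Arora~\cite{Arora} and
Mitchell~\cite{Mitchell} found approximation schemes for tours and Steiner
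trees, and Rao and Smith~\cite{RS} accelerated them using spanners. Arora's
method was recently adapted to decoding problems with point-like
boundaries~\cite{GWK,Walters}. For $p\ge2$, deforming a chain to successively
coarser grids gives a logarithmic approximation (compare~\cite{RYoung}). We
know of no earlier approximation scheme for least-area chains with $p\ge2$,
apart from integer chains of codimension one.

We prove the following for all fixed $1\le p<d$.
\begin{itemize}
\item For finite coefficient groups, the problem on the unweighted cubical
  grid has an approximation scheme that runs in almost linear time
  (Theorem~\ref{thm:main}).
\item For integer or finite coefficients and weights of bounded ratio, it has
  a quasi-polynomial time approximation scheme (Theorem~\ref{thm:qptas}).
\item Plateau's problem for Euclidean area has an approximation scheme that is
  polynomial for finite groups and quasi-polynomial for $\Z$. The input is
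  polyhedral, with integer coordinates in unary (Theorem~\ref{thm:plateau}).
\item The exact problem on the unweighted grid is NP-hard over $\Z$ for
  $2\le p\le d-2$, and over $\Z_2$ for $2\le p\le d-1$
  (Theorem~\ref{thm:hard}). Thus, unless $\mathrm P=\mathrm{NP}$, codimension
  one and minimum cost flow ($p=1$) are the only tractable cases over $\Z$.
\end{itemize}

We start from Arora's randomly shifted dissection. A curve crosses the
boundary of a cube in a few points, but a surface crosses it in a
$(p-1)$-chain. Recording a chain at relative resolution $1/m$ takes a number of
states exponential in a power of $m$, and it causes a relative error of $1/m$
at each of the $\log n$ levels. This leads to $m\approx\log n$ and to
quasi-polynomial time.

The main new idea is that the errors need not accumulate over the levels. We
construct a set of cells that is only polylogarithmically larger than the
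optimum and essentially contains a nearly optimal chain. A heavy-path rule, in
the spirit of~\cite{ST}, then predicts the fine position of that chain from
its coarse position. On a typical piece of the chain the rule fails at only
$(\log\log n)^{O(1)}$ of the levels. Neighboring subproblems that both follow
the prediction agree without having to communicate, so we pay only for the
failures.

\section{Background}

\subsection{Cubical and polyhedral chains}\label{sec:chains}

Fix $1\le p<d$. The coefficient group $\Gamma$ is either $\Z$ with its
absolute value, or a fixed finite abelian group with an integer-valued norm
$\abs{\cdot}$. On $\Z_q$ we use the distance to the nearest multiple of $q$.
Distances in space are $\ell^\infty$ distances unless stated otherwise.

A \emph{cell} is a product of $d$ factors, each an integer or an interval
$[k,k+1]$ with $k\in\Z$. It is oriented by the order of the coordinates. Its
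\emph{direction} is the set $I$ of indices of the interval factors. A
\emph{cubical chain} $x$ is a finite $\Gamma$-combination of cells of one
dimension, and $\norm{x}=\sum_\sigma\abs{x(\sigma)}$. A cell \emph{belongs} to
a set $Q$ if its lowest vertex lies in $Q$. We write $x|_Q$ for the part of
$x$ on the cells that belong to $Q$.

We also use coarser grids, with vertex set $h_1\Z\times\dots\times h_d\Z$. When
all $h_i$ equal $h$ we speak of the \emph{$h$-grid}. Chains of coarser grids
are regarded as cubical chains by subdivision, and $\norm{\cdot}$ is computed
after subdivision. So a nonzero $p$-chain of the $h$-grid has norm at least
$h^p$.

A \emph{polyhedral chain} is a finite $\Gamma$-combination of oriented convex
polytopes, up to subdivision. Its \emph{mass} $\M$ is the sum of their
Euclidean volumes weighted by the norms of the coefficients, in a
representation without overlaps. For cubical chains $\M(x)=\norm{x}$.

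Our complex is either the box $[0,n]^d$, or the torus $(\R/n\Z)^d$ with $n$ a
power of two. The first case reduces to the second. If $n'\ge2n$, applying
$u\mapsto\min(n,\operatorname{dist}(u,n'\Z))$ in each coordinate retracts the
torus of side $n'$ onto $[0,n]^d$. We call this map \emph{folding}. It sends
cells onto cells of the same or lower dimension and does not increase mass. It
does not increase weight either, if the cells outside the box are given the
largest weight that occurs in the box.

\subsection{Deformation to a grid}

We need two forms of the deformation theorem of Federer and
Fleming~\cite{FF,White}. The first loses nothing in area, as in Hanan's
theorem on rectilinear Steiner trees~\cite{Hanan}.

\begin{lemma}\label{lem:snap}
  For every positive integer $h$ there are random additive maps $P,H$ on
  cubical chains in $\R^d$ with the following properties. The map $P$ is a
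  chain map onto the chains of the $h$-grid and fixes those chains. Both maps
  preserve the property of being supported in a given closed box with corners
  in $h\Z^d$. Moreover
  \[
  x-Px=\partial Hx+H\partial x,\qquad \E\norm{Px}\le\norm{x},\qquad
  \E\norm{Hx}\le dh\norm{x}.
  \]
\end{lemma}
\begin{proof}
  In one dimension let $\psi(u)=h\lfloor(u+\xi)/h\rfloor$, with $\xi$ uniform
  in $\{0,\dots,h-1\}$. Let $P$ send the vertex $u$ to $\psi(u)$ and the edge
  $[u,u+1]$ to $[\psi(u),\psi(u+1)]$, which has expected length $1$. Let $H$
  send $u$ to the path from $\psi(u)$ to $u$, and edges to zero. In $d$
  dimensions take independent copies and put $P=P_1\otimes\dots\otimes P_d$ and
  $H=\sum_iP_1\otimes\dots\otimes P_{i-1}\otimes H_i\otimes\mathrm{id}
  \otimes\dots\otimes\mathrm{id}$, with the usual signs. The bounds follow
  cell by cell from independence.
\end{proof}

\begin{lemma}\label{lem:deform}
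  Given finitely many polyhedral chains, there are random additive maps
  $P,H$, defined on these chains and their boundaries, such that $PR$ is
  cubical, $\partial P=P\partial$, and
  \[
  R-PR=\partial HR+H\partial R,\qquad \E\,\M(PR)+\E\,\M(HR)\le C_d\,\M(R).
  \]
  Any subcomplex of the unit grid that contains $\supp R$ also supports $PR$
  and $HR$. In particular $HR=0$ for a $k$-chain $R$ in the $k$-skeleton, and
  $PR=R$ for cubical $R$.
\end{lemma}
\begin{proof}
  Take a large integer $J$ and independent uniform
  $\xi_1,\dots,\xi_d\in\{0,1/J,\dots,(J-1)/J\}$. Let $\psi_i\colon\R\to\R$ be
  the continuous map that fixes the integers, is linear on each
  \emph{exceptional} interval $[k+\xi_i,k+\xi_i+1/J]$, $k\in\Z$, and is
  constant between these intervals. Let $P$ be the push-forward by
  $\Psi=\psi_1\times\dots\times\psi_d$. Let $H$ be given by the homotopy from
  $\Psi$ to the identity that moves one coordinate at a time. This homotopy
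  preserves every closed cell and sweeps out polyhedral chains.

  The projection of a $k$-dimensional polytope of diameter $\rho$ to $k+1$
  coordinates meets $O((\rho J+1)^k)$ cubes of the $1/J$-grid. So the
  probability that one of its points has $k+1$ exceptional coordinates is
  $O((\rho+1)^k/J)$. For large $J$, with probability at least $1/2$ this
  happens for no face of the given polytopes. Then $\Psi$ maps each $k$-face
  into the $k$-skeleton, for every $k$, and hence $PR$ is cubical.

  The Jacobian of $\Psi$ on a $k$-face is at most
  $\sum_{\abs I=k}\prod_{i\in I}\psi_i'$, and each product has mean $1$. The
  same estimate applies to each stage of the homotopy, in which points move by
  at most $1$. Conditioning on the event above at most doubles these
  expectations.
\end{proof}

In this proof $J$ is polynomial in the number and the diameter of the faces.
So for rational input all choices of $\xi_1,\dots,\xi_d$ can be tried in time
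polynomial in these quantities and the input length.

\section{Problem formulation}

Given a $p$-chain $c$ and weights $w$ on the $p$-cells, the optimal homologous
chain problem is to minimize $\sum_\sigma w(\sigma)\abs{x(\sigma)}$ over all
$x=c+\partial y$. To include Euclidean area we allow slightly more general
objectives. Until Section~\ref{sec:euclid} we work on the torus of side $n$,
where $n$ is a large power of two, and we put $T=d\log_2n$.

\begin{definition}
  A \emph{tile system} with bound $\Lambda$ is a set of cubical $p$-chains,
  called \emph{tiles}. Each tile has diameter and norm at most $\Lambda$ and a
  rational \emph{price} in $[1/\Lambda,\Lambda]$. For every $p$-cell $\sigma$
  the chain $\gamma\sigma$ must be a tile, for all $\gamma\ne0$ if $\Gamma$ is
  finite and for $\gamma=\pm1$ if $\Gamma=\Z$. The \emph{cost} $\Phi(x)$ is the
  least total price of a list of tiles with sum $x$. The cost $\Phi_Q(x)$ is
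  defined in the same way, using only tiles all of whose cells belong to $Q$.
\end{definition}

Weights between two positive constants give a tile system whose tiles are
single cells. In general,
\begin{equation}\label{eq:cost}
  \Phi(x+x')\le\Phi(x)+\Phi(x'),\qquad
  \Lambda^{-2}\norm{x}\le\Phi(x)\le\Lambda\norm{x}.
\end{equation}
We fix a chain $x^*$ of least cost homologous to $c$ and write
$\opt=\Phi(x^*)$. Implied constants may depend on $d$, $\Gamma$, $\Lambda$ and
the constants in Definition~\ref{def:scalable}, but not on $n$, $c$ or the
parameters $m,D$ introduced below.

\begin{lemma}\label{lem:local}
  Let $m$ divide $n$. For a uniformly random integer translate of the
  partition of the torus into half-open cubes $Q$ of side $m$, we have
  $\E\sum_Q\Phi_Q(x|_Q)\le(1+O(1/m))\,\Phi(x)$.
\end{lemma}
\begin{proof}
  Each tile of an optimal list is split by the partition with probability
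  $O(1/m)$. If it is split, replace it by single cells, at a price of at most
  $\Lambda^2$.
\end{proof}

The main theorem needs one more property: a coarse boundary has a nearly
optimal filling inside a fixed sparse set.

\begin{definition}\label{def:scalable}
  Let $0\le\delta\le1$. A translation invariant tile system is
  \emph{$\delta$-scalable} if for each power of two $h<n$ there is an
  $h\Z^d$-periodic set $Y_h$ of $p$-cells, with $O(h^p)$ cells per period and
  computable in time $O(h^d)$, such that the following holds. Let $Q$ be a
  closed cube of side at most $n/2$ with corners in $h\Z^d$. Let $z$ be a
  $p$-chain in $Q$ whose boundary is a chain of the $h$-grid. Then some chain
  $z'$, supported on cells of $Y_h$ within distance $O(h)$ of $Q$, satisfies
  $\partial z'=\partial z$ and $\Phi(z')\le(1+\delta)\Phi(z)$.
\end{definition}

The unweighted cost $\Phi=\norm{\cdot}$ is $0$-scalable. Take for $Y_h$ the
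$p$-skeleton of the $h$-grid, and for $z'$ the best outcome of $Pz$ in
Lemma~\ref{lem:snap}.

\section{Bounded weights and integer coefficients}\label{sec:dp}

We first set up the dynamic program and analyze it in the simplest way. This
works for all coefficient groups and all tile systems.

\subsection{Coarsening one coordinate at a time}\label{sec:coarsen}

Move the origin to a uniformly random vertex $s$ of the torus. Let $G_0$ be the
unit grid. For $0\le t<T$, obtain $G_{t+1}$ from $G_t$ by doubling the side
length in coordinate $1+(t\bmod d)$. All sides of $G_t$ are within a factor $2$
of $h_t=2^{t/d}$, and $G_T$ has a single vertex.

Let $h$ be the side of $G_t$ that is doubled. Define $\pi_t$ and $H_t$ on the
corresponding factor of a cell by the following table, and extend them to
cells with the usual signs.
\[
\begin{array}{c|cccc}
 & 2kh & (2k+1)h & [2kh,(2k+1)h] & [(2k+1)h,(2k+2)h]\\ \hline
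\pi_t & 2kh & 2kh & 0 & [2kh,(2k+2)h]\\
H_t & 0 & [2kh,(2k+1)h] & 0 & 0
\end{array}
\]
Then $\pi_t$ is a chain map from $G_t$ to $G_{t+1}$, and
$\mathrm{id}-\pi_t=\partial H_t+H_t\partial$. For a $p$-chain $x$ put $x_0=x$
and $x_{t+1}=\pi_tx_t$.

A \emph{prism} at step $t$ is a $(p+1)$-cell $\tau$ of $G_t$ whose factor in
the doubled coordinate has the form $[2kh,(2k+1)h]$. Let $\tau^-$ and $\tau^+$
be its faces at $2kh$ and $(2k+1)h$. The face $\tau^-$ is also a cell of
$G_{t+1}$. The chain $H_tx_t$ is supported on prisms, and for a sign
$\sg(\tau)$ we have
\begin{equation}\label{eq:prism}
  (H_tx_t)(\tau)=\sg(\tau)\,x_t(\tau^+),\qquad
  x_{t+1}(\tau^-)=x_t(\tau^-)+x_t(\tau^+).
\end{equation}

Put $f_t=H_t\partial c_t$ and $f=c_T+\sum_{t<T}f_t$. Let $x$ be homologous to
$c$. Then $\partial x_t=\partial c_t$. Also $x_T=c_T$, because the boundary
operator of $G_T$ vanishes. Hence
\begin{equation}\label{eq:recursion}
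  x_t=x_{t+1}+\partial H_tx_t+f_t,\qquad x=f+\sum_{t<T}\partial H_tx_t .
\end{equation}
In particular $f$ is homologous to $c$.

The coefficients of $x_t$ have a simple description. A \emph{fiber} is the set
of all unit $p$-cells with a given direction $I$ and given factors in the
coordinates of $I$. Its cells are indexed by their positions in the other
$d-p$ coordinates. The half-open boxes of $G_t$ in those coordinates partition
the fiber into \emph{blocks} of step $t$. The blocks of all steps form a rooted
tree in which each internal node has one or two children.

For a $p$-cell $\sigma$ of $G_t$, take the last unit interval of each of its
interval factors. These determine a fiber. Let $B(\sigma)$ be the step-$t$
block of that fiber which contains the position of $\sigma$. By induction on
$t$,
\begin{equation}\label{eq:block}
  x_t(\sigma)=\sum_{\sigma'\in B(\sigma)}x(\sigma').
\end{equation}
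We say that the fibers which arise in this way are \emph{read} at step $t$.
For a fixed fiber of direction $I$, the tree of blocks depends only on the
coordinates of $s$ outside $I$. The event that it is read at step $t$ depends
only on the coordinates of $s$ in $I$, and has probability $O(h_t^{-p})$. With
\eqref{eq:prism} and \eqref{eq:recursion} this gives
\begin{equation}\label{eq:expected}
  \E\sum_{t<T}h_t^p\sum_\sigma\abs{x_t(\sigma)}=O(T)\norm{x},\qquad
  \E\norm{f}=O(T)\opt .
\end{equation}

\subsection{Windows and labelings}

Let $m\le n$ be a power of two, and let $\omega$ be a uniformly random vertex
independent of $s$. For each $t\le T$, partition the torus into congruent
half-open boxes, one of which has lowest vertex $\omega$. Their sides are $m$
times those of $G_t$, truncated at $n$. These boxes are the \emph{windows} of
step $t$. A window $Q$ of step $t<T$ lies in a unique window $Q'$ of step
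$t+1$, its \emph{parent}. The windows form a tree with $O(n^d)$ nodes, whose
leaves are the windows of step $0$.

A window of step $t$ \emph{sees} a cell of $G_t$ if their distance is at most
$3dh_t$. Each window sees $O(m^d)$ cells, and each cell is seen by $O(1)$
windows of its step. Since $3dh_t+2h_t\le3dh_{t+1}$, we have:
\begin{quote}
  $(*)$\quad If $Q$ sees a cell $\sigma$ of $G_t$, then $Q$ sees every cell of
  $G_t$ that contains $\sigma$, and $Q'$ sees every cell of $G_{t+1}$ that
  meets $\sigma$.
\end{quote}
A prism is \emph{shared} if it is seen by two windows of its step. A fixed
prism is shared with probability $O(1/m)$ over the choice of $\omega$.

\begin{definition}
  A \emph{labeling} assigns to each window $Q$ of step $t<T$ two chains of
  $G_t$: a chain $x_Q$ on the $p$-cells seen by $Q$, and a chain $y_Q$ on the
  prisms seen by $Q$. At the root, $x_Q=c_T$. We require
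  \begin{equation}\label{eq:compatible}
    x_Q(\sigma)=(x_{Q'}+\partial y_Q+f_t)(\sigma)
    \quad\text{for every $p$-cell $\sigma$ seen by $Q$.}
  \end{equation}
\end{definition}

By \eqref{eq:recursion} and $(*)$, every $x$ homologous to $c$ \emph{induces} a
labeling, by restriction of $x_t$ and $H_tx_t$. In a general labeling,
neighboring windows need not agree. For a prism $\tau$, let $\Delta(\tau)$ be
the maximum of $\abs{y_Q(\tau)-y_{\tilde Q}(\tau)}$ over all windows
$Q,\tilde Q$ of its step that see it.

\begin{lemma}\label{lem:glue}
  From any labeling one can compute a chain $\bar x$ homologous to $c$ with
  \[
  \Phi(\bar x)\le\sum_{Q\text{ leaf}}\Phi_Q(x_Q|_Q)
  +O(1)\sum_{t<T}h_t^p\sum_{\tau\text{ at step }t}\Delta(\tau).
  \]
\end{lemma}
\begin{proof}
  Put $y_t=\sum_Qy_Q|_Q$, summing over the windows of step $t$, and
  $\bar x=f+\sum_t\partial y_t$. This chain is homologous to $c$. Let $\sigma$
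  be a unit $p$-cell, and let $Q_0,Q_1,\dots,Q_T$ be the windows to which it
  belongs. After subdivision, \eqref{eq:compatible} holds for $Q_t$ at
  $\sigma$. Indeed, either $\sigma$ lies in a $p$-cell of $G_t$, which $Q_t$
  then sees, or all terms vanish at $\sigma$. Summing over $t$ gives
  \[
  \bar x(\sigma)-x_{Q_0}(\sigma)=\sum_{t<T}\partial(y_t-y_{Q_t})(\sigma).
  \]
  A prism $\tau$ at step $t$ whose boundary contains $\sigma$ is seen by
  $Q_t$, so $\abs{(y_t-y_{Q_t})(\tau)}\le\Delta(\tau)$. The boundary of $\tau$
  has $O(h_t^p)$ unit cells. Therefore
  $\norm{\bar x-\sum_{Q\text{ leaf}}x_Q|_Q}$ is at most a constant times
  $\sum_th_t^p\sum_\tau\Delta(\tau)$. Now apply \eqref{eq:cost}.
\end{proof}

Condition \eqref{eq:compatible} involves only a window and its parent. So
dynamic programming on the tree minimizes any objective that is a sum of
terms, each depending on the labels of one window and its parent. The work per
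window is quadratic in the number of possible labels. The value $\Phi_Q(x)$ at
a leaf can be found by enumeration in time $(m+\norm{x})^{O(m^d)}$, because
there are $O(m^d)$ tiles and each is used $O(\norm{x})$ times.

\begin{theorem}\label{thm:qptas}
  Let $\Gamma$ be $\Z$ or finite. For every tile system and $0<\eps<1$, a
  chain homologous to $c$ of cost at most $(1+\eps)\opt$ can be computed with
  $(n+\norm{c})^{O((\eps^{-1}\log n)^d)}$ arithmetic operations. In particular
  this holds for arbitrary weights of bounded ratio on the box or the torus.
\end{theorem}
\begin{proof}
  We have $\Delta(\tau)=0$ unless $\tau$ is shared, and always
  $\Delta(\tau)\le\sum_Q\abs{y_Q(\tau)}$. So for a suitable constant $C$ the
  bound in Lemma~\ref{lem:glue} is at most
  \[
  \sum_{Q\text{ leaf}}\Phi_Q(x_Q|_Q)
  +C\sum_{t<T}h_t^p\sum_{Q\text{ of step }t}\;
  \sum_{\tau\text{ shared}}\abs{y_Q(\tau)}.
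  \]
  Minimize this over labelings whose coefficients have norm at most
  $\Lambda^3\norm{c}$. The labeling induced by $x^*$ is one of them, by
  \eqref{eq:cost} and \eqref{eq:block}. By Lemma~\ref{lem:local} and
  \eqref{eq:expected}, its expected value is $(1+O(T/m))\opt$. Take
  $m=\Theta(T/\eps)$ and try all $s$ and $\omega$. If this $m$ exceeds $n$,
  take $m=n$; then there is one window per step and no error.
\end{proof}

\section{Finite coefficient groups}\label{sec:finite}

In this section $\Gamma$ is finite. Our goal is to replace the error $T/m$ by
$(\log T)^3/m$.

\subsection{A light set of cells}

The set $Y$ below plays the role of the light spanners of Rao and
Smith~\cite{RS}. It is much heavier than theirs, but only the logarithm of its
relative size will matter.

\begin{lemma}\label{lem:light}
  Let the tile system be $\delta$-scalable. In time $n^dT^{O(1)}$ one can
  compute a random set $Y$ of $p$-cells for which there is a chain $x$
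  homologous to $c$, depending on the random choices, with
  \[
  \E\,\Phi(x)\le(1+\delta+O(1/T))\opt,\qquad
  \E\abs{Y}=O(T^{3d+8})\opt,\qquad
  \E\abs{\supp x\setminus Y}=O(1/T)\opt .
  \]
  Here $\supp x$ is the set of $p$-cells with nonzero coefficient.
\end{lemma}
\begin{proof}
  \emph{The set $Y$.} Compute $f$ as in Section~\ref{sec:coarsen}, so that
  $\E\norm{f}=O(T)\opt$. Let $r$ be the power of two in $[T^3,2T^3)$. Choose a
  new independent random origin, and consider the half-open dyadic cubes of
  sides $r,2r,\dots,n/2$. For such a cube $Q$ of side $\ell$ put $h=\ell/r$,
  and let $3Q$ be the union of $Q$ and the adjacent cubes of the same side.
  Call $Q$ \emph{heavy} if $\norm{f|_{3Q}}\ge h^p/r^2$. The set $Y$ consists of
  \begin{itemize}
  \item all $p$-cells that belong to a cube $Q$ of side $r$ with $f|_Q\ne0$;
  \item for each heavy $Q$, the cells of $Y_h$ within the distance $O(h)$ of
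    $Q$ given by Definition~\ref{def:scalable}.
  \end{itemize}
  There are at most $3^dr^2\norm{f}/h^p$ heavy cubes of a given side, and each
  contributes $O(r^dh^p)$ cells. So $\abs{Y}=O(Tr^{d+2})\norm{f}$, which gives
  the second bound.

  \emph{The chain $x$.} Let $z=x^*-f$, which is a cycle. Call $Q$ \emph{free}
  if $\norm{f|_Q}\le\norm{x^*|_Q}/r$. Let $\mathcal F$ be the family of maximal
  free cubes; these are disjoint. Each $Q\in\mathcal F$ satisfies
  \[
  \norm{x^*|_Q}\le r\norm{f|_{3Q}}.
  \]
  If $\ell<n/2$, this holds because the dyadic parent of $Q$ lies in $3Q$ and
  is not free. If $\ell=n/2$, then $3Q$ is the whole torus and
  $\norm{x^*}\le\Lambda^3\norm{f}\le r\norm{f}$. Consequently, if
  $Q\in\mathcal F$ is not heavy then $\norm{z|_Q}\le(r+1)h^p/r^2\le h^p/4$.

  For each $Q\in\mathcal F$ apply Lemma~\ref{lem:snap} with the $h$-grid, and
  put $e_Q=H\partial(z|_Q)$. With probability at least $1/2$,
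  \begin{equation}\label{eq:eQ}
    \norm{e_Q}\le2dh\norm{\partial(z|_Q)}.
  \end{equation}
  If $Q$ is not heavy, then $P(z|_Q)=0$ with probability at least $3/4$. Fix an
  outcome for which \eqref{eq:eQ} holds, and for which $P(z|_Q)=0$ if $Q$ is not
  heavy.

  The chain $z|_Q-e_Q$ lies in the closure of $Q$, and its boundary
  $\partial P(z|_Q)$ is a chain of the $h$-grid. If $Q$ is heavy, let $z'_Q$ be
  the replacement for $z|_Q-e_Q$ given by Definition~\ref{def:scalable}.
  Otherwise let $z'_Q=0$. In both cases $z|_Q-e_Q-z'_Q$ is a cycle in a box of
  side $n/2+O(n/r)<n$, so it is a boundary. Thus
  \[
  x=x^*-\sum_{Q\in\mathcal F}(z|_Q-e_Q-z'_Q)
   =x^\circ+\sum_{Q\in\mathcal F}(f|_Q+e_Q+z'_Q)
  \]
  is homologous to $c$. Here $x^\circ$ is the part of $x^*$ that belongs to no
  free cube. A cell of $x^\circ$ belongs to a cube of side $r$ that is not
  free, so it lies in $Y$. The cells of $f$ and of each $z'_Q$ also lie in $Y$.
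  Hence $\abs{\supp x\setminus Y}\le\sum_Q\norm{e_Q}$.

  \emph{The estimates.} Since $z$ is a cycle, a $(p-1)$-cell can occur in
  $\partial(z|_Q)$ only if the $p$-cells containing it belong to more than one
  cube of side $\ell$. This has probability $O(1/\ell)$. So for fixed $f$, the
  sum of $\norm{\partial(z|_Q)}$ over \emph{all} cubes of side $\ell$ has mean
  $O(\norm{z}/\ell)$. Summing \eqref{eq:eQ} over the at most $T$ side lengths
  gives
  \[
  \E\sum_{Q\in\mathcal F}\norm{e_Q}=O(T/r)\,\E\norm{z}=O(1/T)\opt ,
  \]
  which proves the third bound. Finally, \eqref{eq:cost} and the choice of
  $z'_Q$ give
  \[
  \Phi(x)\le(1+\delta)\Bigl(\Phi(x^\circ)+\sum_{Q\in\mathcal F}\Phi(x^*|_Q)\Bigr)
  +3\Lambda\sum_{Q\in\mathcal F}\bigl(\norm{f|_Q}+\norm{e_Q}\bigr).
  \]
  The large bracket is at most the sum of $\Phi(x^*|_Q)$ over all cubes of side
  $r$. By Lemma~\ref{lem:local} its mean is $(1+O(1/r))\opt$. Also
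  $\sum_{Q\in\mathcal F}\norm{f|_Q}\le\norm{x^*}/r$, since the cubes are free.
  The first bound follows.
\end{proof}

\subsection{Regular cells}

Fix $Y$ and an integer $D\ge1$. Then choose the shifts $s$ and $\omega$ of
Section~\ref{sec:dp} afresh. Among the children of each block, call the one
with the most cells of $Y$ \emph{preferred}; in case of a tie take the lower
one. The root of each fiber also counts as preferred. A block of step $t$ is
\emph{regular} if it and all its ancestors of step less than $t+D$ are
preferred. A $p$-cell $\sigma$ of $G_t$ is \emph{regular} if $B(\sigma)$ is.

The next two lemmas say that regular cells are locally as sparse as a
$p$-dimensional surface, and that they nevertheless carry almost all of a
chain in $Y$ at almost all steps.

\begin{lemma}\label{lem:sparse}
  If $t\le k\le\min(t+D,T)$, then a ball of radius $O(h_k)$ meets
  $O((h_k/h_t)^p)$ regular $p$-cells of $G_t$.
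\end{lemma}
\begin{proof}
  There are $O((h_k/h_t)^p)$ choices for the direction and the interval
  factors of such a cell $\sigma$. They determine the fiber of $B(\sigma)$.
  Within that fiber, $B(\sigma)$ lies in one of $O(1)$ blocks of step $k$. Each
  of those contains at most one regular block of step $t$, reached by passing
  repeatedly to the preferred child.
\end{proof}

\begin{lemma}\label{lem:irregular}
  Let $x$ be a $p$-chain that does not depend on $s$, and let $X=\supp x$. Then
  \[
  \E\sum_{t<T}h_t^p\,\#\{\sigma\in G_t\text{ irregular}:x_t(\sigma)\ne0\}
  =O(D)\bigl(D\abs{X}+2^{-D}\abs{Y}+T\abs{X\setminus Y}\bigr).
  \]
\end{lemma}
\begin{proof}
  Fix a fiber and its tree of blocks. Suppose that it contains $\kappa$ cells
  of $X$, $\eta$ cells of $Y$, and $\kappa'$ cells of $X\setminus Y$. Call a
  block \emph{occupied} if it meets $X$. The \emph{size} of a block is its
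  number of cells of $Y$.

  A block that is not preferred has at most half the size of its parent. So
  the non-preferred blocks with size in $[2^i,2^{i+1})$ are pairwise disjoint,
  and at most $\min(\kappa,\eta/2^i)$ of them are occupied. At most $T\kappa'$
  occupied blocks below the root have size zero. Use the bound $\kappa$ for
  $i<D$ and the bound $\eta/2^i$ for $i\ge D$. It follows that at most
  $D\kappa+2^{1-D}\eta+T\kappa'$ occupied blocks are not preferred.

  \emph{Mark} these blocks, and also the at most $2\kappa$ occupied blocks that
  have an occupied sibling. From an occupied irregular block, go up to the
  nearest marked block, which may be the block itself. This takes fewer than
  $D$ steps. Every unmarked block on the way is the only occupied child of its
  parent. So the starting block is determined by the marked block and the
  number of steps. Hence the fiber has at most
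  $D\bigl((D+2)\kappa+2^{1-D}\eta+T\kappa'\bigr)$ occupied irregular blocks.

  By \eqref{eq:block}, each cell counted in the lemma corresponds to an
  occupied irregular block of step $t$ in a fiber that is read at step $t$.
  Given its tree of blocks, a fiber is read at step $t$ with probability
  $O(h_t^{-p})$. Now sum over the fibers.
\end{proof}

\subsection{Prediction and gluing}

Consider a labeling, a window $Q$ of step $t<T$, and a prism $\tau$ seen by
$Q$. The \emph{prediction} for $y_Q(\tau)$ is
\[
\hat y_Q(\tau)=
\begin{cases}
  \sg(\tau)\,x_{Q'}(\tau^-) & \text{if $\tau^+$ is regular,}\\
  0 & \text{otherwise.}
\end{cases}
\]
We say that $Q$ \emph{deviates} at $\tau$ if $y_Q(\tau)\ne\hat y_Q(\tau)$. The
prism $\tau$ is \emph{deep} if it is seen by two windows of step $t$ whose
ancestors at step $\min(t+D,T)$ are different. A fixed prism is deep with
probability $O(2^{-D/d}/m)$ over the choice of $\omega$. Define
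\[
\pen(Q)=h_t^p\Bigl(D\cdot\#\{\text{shared }\tau: Q\text{ deviates at }\tau\}
+\#\{\text{deep }\tau:y_Q(\tau)\ne0\}\Bigr).
\]
This penalty depends only on the labels of $Q$ and its parent. Nevertheless it
controls all disagreements between neighboring windows.

\begin{lemma}\label{lem:disputes}
  Every labeling satisfies
  $\sum_{t<T}h_t^p\sum_\tau\Delta(\tau)=O(1)\sum_Q\pen(Q)$.
\end{lemma}
\begin{proof}
  Since $\Gamma$ is finite, $\Delta(\tau)=O(1)$. So it suffices to charge
  $h_t^p$ to the penalties for each prism $\tau$ at step $t$ that is seen by
  windows $Q,\tilde Q$ with $y_Q(\tau)\ne y_{\tilde Q}(\tau)$. Such a prism is
  shared, and one of the two values is nonzero. If $\tau$ is deep, or if
  $\tau^+$ is irregular, that nonzero value is penalized directly.

  Suppose then that $\tau$ is not deep and $\tau^+$ is regular. Let
  $Q_k,\tilde Q_k$ be the ancestors of the two windows at step $k$. We trace
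  the disagreement upwards by two rules.
  \begin{enumerate}
  \item Suppose that $y_{Q_k}$ and $y_{\tilde Q_k}$ differ at a prism $\tau_k$
    seen by both windows. If one of them deviates at $\tau_k$, stop. Otherwise
    the two predictions differ. Then $x_{Q_{k+1}}$ and $x_{\tilde Q_{k+1}}$
    differ at $\tau_k^-$.
  \item Suppose that $x_{Q_k}$ and $x_{\tilde Q_k}$ differ at a $p$-cell
    $\sigma$ seen by both windows. Then $k<T$. By \eqref{eq:compatible}, either
    $y_{Q_k}$ and $y_{\tilde Q_k}$ differ at a prism containing $\sigma$, or
    $x_{Q_{k+1}}$ and $x_{\tilde Q_{k+1}}$ differ at a $p$-cell of $G_{k+1}$
    containing $\sigma$.
  \end{enumerate}
  By $(*)$, each new cell is seen by both windows of its step. So the process
  continues until it stops with a deviation at some prism $\tau_k$. There
  $Q_k\ne\tilde Q_k$. Hence $\tau_k$ is shared, and $k<t+D$ because $\tau$ is
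  not deep. Consecutive cells in the process meet, and there are at most two
  per step. So $\tau$ lies within distance $O(h_k)$ of $\tau_k$. Charge $\tau$
  to this deviation.

  A deviation at step $k$ is charged from at most $D$ steps $t$. By
  Lemma~\ref{lem:sparse}, it is charged by $O((h_k/h_t)^p)$ prisms of step $t$,
  since their faces $\tau^+$ are regular and distinct. Its total charge is
  therefore $O(Dh_k^p)$, which its penalty covers.
\end{proof}

\begin{theorem}\label{thm:main}
  Let $\Gamma$ be finite and let the tile system be $\delta$-scalable. There is
  a randomized algorithm with running time $n^{d+o(1)}$ that returns a chain
  $\bar x$ homologous to $c$ with
  \[
  \E\,\Phi(\bar x)\le\bigl(1+\delta+O((\log n)^{-1/(d+2)})\bigr)\opt .
  \]
  The same bound can be achieved deterministically in time $n^{5d+o(1)}$. For
  the unweighted problem on the box or the torus, both statements hold with
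  $\delta=0$.
\end{theorem}
\begin{proof}
  Compute $Y$ by Lemma~\ref{lem:light}, and let $x$ be the chain provided
  there, with support $X$. Put $D=\lceil(3d+8)\log_2T\rceil$, and let $m$ be a
  power of two of order $(\log n)^{1/(d+1)}$. Choose $s$ and $\omega$. By
  dynamic programming, find a labeling that minimizes
  \begin{equation}\label{eq:objective}
    \sum_{Q\text{ leaf}}\Phi_Q(x_Q|_Q)+C\sum_Q\pen(Q).
  \end{equation}
  (The factors $h_t^p$ may be rounded up to integers.) For a large enough
  constant $C$, Lemmas~\ref{lem:glue} and~\ref{lem:disputes} turn this labeling
  into a chain $\bar x$ whose cost is at most \eqref{eq:objective}. Each window
  has $\abs{\Gamma}^{O(m^d)}$ labels, so the running time is
  $n^dT^{O(1)}m^{O(m^d)}=n^{d+o(1)}$.

  It remains to evaluate \eqref{eq:objective} on the labeling induced by $x$.
  We claim that a deviation at $\tau$ forces $x_t$ to be nonzero on an
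  irregular cell among $\tau^+$ and $\tau^-$. If $\tau^+$ is irregular, a
  deviation means $x_t(\tau^+)\ne0$. If $\tau^+$ is regular, then $B(\tau^+)$ is
  preferred. Its sibling $B(\tau^-)$ is then not preferred, so $\tau^-$ is an
  irregular cell of $G_t$. By \eqref{eq:prism}, a deviation now means
  $x_t(\tau^-)\ne0$. This proves the claim.

  Take expectations first over $\omega$ and then over $s$. Use the claim and
  Lemma~\ref{lem:irregular} for the deviations, and \eqref{eq:expected} for the
  deep prisms. We obtain
  \[
  \E_{s,\omega}\sum_Q\pen(Q)=O\Bigl(\frac{D^2}{m}\Bigr)
  \bigl(D\abs{X}+2^{-D}\abs{Y}+T\abs{X\setminus Y}\bigr)
  +O\Bigl(\frac{T2^{-D/d}}{m}\Bigr)\norm{x}.
  \]
  By Lemma~\ref{lem:light} and the choice of $D$, the mean of the right side is
  $O(D^3/m)\opt$. By Lemma~\ref{lem:local}, the first sum in
  \eqref{eq:objective} has mean at most $(1+O(1/m))\,\E\,\Phi(x)$. The stated
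  bound follows because $D^3/m=O((\log n)^{-1/(d+2)})$.

  The only random choices are four vertices of the torus: two in
  Lemma~\ref{lem:light}, and then $s$ and $\omega$. Trying all of them gives
  the deterministic algorithm.
\end{proof}

\begin{remark}
  The algorithm uses $c$ only through $\partial c$ and $c_T$, and there are
  $O(1)$ possibilities for $c_T$. So it also finds a nearly lightest chain with
  a given boundary on the torus, over all homology classes. For $\Gamma=\Z_2$
  this is approximate minimum-weight decoding, for one type of Pauli error, of
  the toric code with qubits on the $p$-cells.
\end{remark}

\section{Euclidean area}\label{sec:euclid}

For a polyhedral boundary $b$ in $\R^d$, let $g(b)$ be the infimum of $\M(R)$
over all polyhedral chains $R$ with $\partial R=b$. This is the value of
Plateau's problem with coefficients in $\Gamma$. We construct a tile system
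that approximates $g$. In this section $O_d(\cdot)$ hides constants that depend
only on $d$.

Fix a small $\eps>0$ and put $\beta=\lceil1/\eps\rceil+1$. For a cubical
$p$-chain $a$ let $\varphi(a)=g(\partial a)+\eps\norm{a}$. This function is
symmetric and subadditive, and $\eps\norm{a}\le\varphi(a)\le2\norm{a}$.

\begin{lemma}\label{lem:finite}
  There is a finite set $\mathcal A$ of nonzero cubical $p$-chains in
  $[0,\beta]^d$ such that every cubical $p$-chain $a$ in this cube is a sum
  $\sum_ja_j$ with $a_j\in\mathcal A$ and
  $\sum_j\varphi(a_j)\le(1+\eps)\varphi(a)$.
\end{lemma}
\begin{proof}
  For finite $\Gamma$ take all nonzero chains. For $\Gamma=\Z$, the limit
  $\varphi_\infty(a)=\lim_k\varphi(ka)/k\le\varphi(a)$ extends to a norm on the
  real chains in the cube. Approximate its unit ball from inside by a polytope
  with rational vertices, and pass to large integral multiples $v_j$ of these
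  vertices. Then every $a$ can be written as $\sum_j\lambda_jv_j$ with
  $\lambda_j\ge0$ and $\sum_j\lambda_j\varphi(v_j)\le(1+\eps/2)\varphi(a)$.
  Round each $\lambda_j$ down. The remainder has bounded norm, and we write it
  as a sum of single cells. This adds at most $\eps\varphi(a)/2$, except for
  finitely many $a$. Let $\mathcal A$ consist of the $v_j$, the single cells
  with either sign, and the nonzero exceptions.
\end{proof}

The tiles of the \emph{Euclidean system} are the integer translates of the
members of $\mathcal A$. To each $a\in\mathcal A$ assign a rational price
between $\varphi(a)$ and $(1+\eps)\varphi(a)$. Also fix a polyhedral chain
$R_a$ in $[0,\beta]^d$, with rational vertices, such that
$\partial R_a=\partial a$ and $\M(R_a)$ is at most the price of $a$. Extend
these choices by translation. This finite table depends only on $p$, $d$,
$\Gamma$ and $\eps$, and it is built into the algorithm. Replacing each tile
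$a$ by $R_a$ turns any chain $x$ into a polyhedral chain with the same boundary
and with mass at most $\Phi(x)$. The next lemma is an approximate converse.

\begin{lemma}\label{lem:tiling}
  Let $R$ be a polyhedral $p$-chain in $\R^d$ whose boundary is cubical. There
  is a list of tiles, contained in the $\beta$-neighborhood of $\supp R$, whose
  sum has boundary $\partial R$ and whose total price is at most
  $(1+O_d(\eps))\M(R)$.
\end{lemma}
\begin{proof}
  Cut $R$ into pieces $R_j$ along a real translate of the $(\beta-1)$-grid.
  Write $\partial R_j=b_j+s_j$, where $b_j$ is a piece of $\partial R$ and $s_j$
  lies in the cuts. By the coarea inequality we can choose a generic translate
  with $\sum_j\M(s_j)\le2d\eps\,\M(R)$.

  Apply Lemma~\ref{lem:deform} to all these chains and put $a_j=PR_j$. Then
  $\sum_j\partial a_j=P\partial R=\partial R$. Each $a_j$ lies in a lattice cube
  of side $\beta$ that contains $R_j$. Since $Hb_j=0$, we have
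  $\partial a_j=\partial(R_j-Hs_j)$. Hence for some outcome of the deformation,
  \[
  \sum_j\varphi(a_j)\le\sum_j\bigl(\M(R_j)+\M(Hs_j)+\eps\M(PR_j)\bigr)
  \le(1+O_d(\eps))\M(R).
  \]
  Finally, decompose each $a_j$ by Lemma~\ref{lem:finite}.
\end{proof}

\begin{lemma}\label{lem:euclid-scalable}
  The Euclidean system is $O_d(\eps)$-scalable.
\end{lemma}
\begin{proof}
  Write $R^{(h)}$ for the dilation of a chain $R$ by the factor $h$. Let $Y_h$
  consist of the $p$-cells within distance $\beta$ of some $R_a^{(h)}$, where
  $a$ ranges over all tiles. Up to translation by $h\Z^d$, these chains are
  dilates of finitely many fixed $p$-dimensional polyhedra. So $Y_h$ has
  $O(h^p)$ cells per period and can be listed in time $O(h^d)$.

  Let $Q$ and $z$ be as in Definition~\ref{def:scalable}. In an optimal list for
  $z$ replace each tile $a$ by $R_a$, and fold the result onto $Q$. This gives a
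  polyhedral chain $R$ in $Q$ with $\partial R=\partial z$ and
  $\M(R)\le\Phi(z)$. Regard $Q$ as a cube in $\R^d$. The chain $R^{(1/h)}$ has
  cubical boundary, so Lemma~\ref{lem:tiling} gives a list of tiles $a_j$ for
  it. The chains $R_{a_j}^{(h)}$ lie within distance $O(h)$ of $Q$. Their
  boundaries are cubical and add up to $\partial z$, and their masses add up to
  at most $(1+O_d(\eps))\Phi(z)$. Apply Lemma~\ref{lem:tiling} again, to each
  $R_{a_j}^{(h)}$, and let $z'$ be the sum of all the resulting tiles.
\end{proof}

\begin{theorem}\label{thm:plateau}
  Fix $p$, $d$, $\Gamma$ and $\eps>0$. Let $c$ be a combination of
  $p$-simplices with vertices in $\{0,\dots,n\}^d$, whose coefficients have
  total norm $U$. One can compute a polyhedral chain with boundary $\partial c$
  and mass at most $(1+\eps)\,g(\partial c)$. The running time is
  $O((n+U)^{O_d(1)})$ if $\Gamma$ is finite, and $\exp O(\log^{d+1}(n+U))$ if
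  $\Gamma=\Z$.
\end{theorem}
\begin{proof}
  It suffices to achieve the ratio $1+O_d(\eps)$. First let $c$ be cubical.
  Place the box in a torus of side $O(n)$, large enough in terms of $\eps$. By
  Lemma~\ref{lem:tiling}, the Euclidean system has
  $\opt\le(1+O_d(\eps))g(\partial c)$. If $\Gamma$ is finite, apply
  Theorem~\ref{thm:main} with Lemma~\ref{lem:euclid-scalable}. If $\Gamma=\Z$,
  apply Theorem~\ref{thm:qptas}. In both cases the output comes with a list of
  tiles that achieves the bound, formed by the lists at the leaves and by
  single cells. Replace each tile $a$ by $R_a$ and fold the result onto the box.

  For general $c$ we need the bound
  \begin{equation}\label{eq:lower}
    g(\partial c)\ge n^{-O_d(1)}\qquad\text{if }\partial c\ne0\text{ and }n\ge2 .
  \end{equation}
  Let $\Pi$ be a $(p-1)$-plane, spanned by vertices of $c$, that carries a
  nonzero part of $\partial c$. Every other plane of dimension at most $p-1$
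  spanned by vertices of $c$ lies in a hyperplane that does not contain $\Pi$
  and has integer coefficients of size $n^{O_d(1)}$. These hyperplanes cut $\Pi$
  into convex regions. On one bounded region, $\partial c$ has constant nonzero
  multiplicity. Let $v$ be the barycenter of $p$ affinely independent vertices
  of that region. Its coordinates have denominators $n^{O_d(1)}$, so its
  Euclidean distance from all the hyperplanes is at least $\rho=n^{-O_d(1)}$.
  Slice any filling of $\partial c$ by the $(d-p+1)$-planes orthogonal to $\Pi$
  through the points $v'\in\Pi$ within $\rho/2$ of $v$. Almost every slice is a
  $1$-chain whose boundary in the ball of radius $\rho/2$ about $v'$ is a
  nonzero multiple of $v'$. So it has mass at least $\rho/2$. Integrating over
  $v'$ proves \eqref{eq:lower}.

  Now dilate $c$ by an integer $k$ and apply Lemma~\ref{lem:deform}. In time
  polynomial in $k$, $n$ and $U$ we get a cubical chain $c'=Pc^{(k)}$ of
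  polynomial norm and a chain $e=H\partial c^{(k)}$. They satisfy
  $\partial c^{(k)}=\partial c'+\partial e$ and
  $\M(e)\le k^{p-1}Un^{O_d(1)}$. Since $g(\partial c^{(k)})=k^pg(\partial c)$, by
  \eqref{eq:lower} some $k\le Un^{O_d(1)}/\eps$ ensures
  $\M(e)\le\eps\,g(\partial c^{(k)})$. Solve the problem for $c'$, add $e$, and
  scale back.
\end{proof}

\section{Hardness of exact optimization}

Earlier reductions, including Barahona's for three-dimensional spin
glasses~\cite{Barahona}, are free to choose the complex or the weights. Here
only the chain $c$ can be chosen. We use a checkerboard pattern to imitate
faces of weight zero.

\begin{theorem}\label{thm:hard}
  The unweighted optimal homologous chain problem on $[0,n]^d$, with $n$ in
  unary, is NP-hard for $\Gamma=\Z$ and every $\Gamma=\Z_q$, $q\ge2$, when
  $2\le p\le d-2$. For $\Gamma=\Z_2$ it is NP-hard when $2\le p\le d-1$.
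\end{theorem}
\begin{proof}
  We begin with $p=2$ and $d=4$. Take a graph on the vertices $1,\dots,V$ with
  $E\ge1$ edges. If $\Gamma=\Z_2$ we reduce from maximum cut. Otherwise we
  reduce from maximum independent set in $3$-regular graphs~\cite{GJ}.

  \emph{The surfaces.} Put $I_u=[3u,3u+1]$ and $I=[0,3V+1]$. For each vertex $u$
  let $B_u$ be the union of
  \begin{itemize}
  \item the column $I_u\times I\times[0,1]\times\{0\}$ and the row
    $I\times I_u\times[3,4]\times\{0\}$;
  \item the posts $I_u\times I_v\times[1,3]\times\{0\}$, for all edges $uv$ with
    $u<v$;
  \item the tube $I_u\times I_u\times\gamma$, where $\gamma$ is the polygonal
    path $(1,0),(1,1),(4,1),(4,0)$.
  \end{itemize}
  This is a $3$-ball. Orient it so that the column has the standard orientation
  of $\R^3$. Because of the tube, the row then has the opposite orientation.
  The oriented spheres $S_u=\partial B_u$ and $S_v$ are disjoint unless $uv$ is
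  an edge. In that case they meet in one square, on which they induce the same
  orientation. The common squares are pairwise disjoint, so each sphere remains
  connected when they are removed. Hence the $2$-cycles in $S=\bigcup_uS_u$ are
  exactly the sums $\sum_u\xi_uS_u$ with $\xi_u\in\Gamma$. Such a sum has
  coefficient $\xi_u+\xi_v$ on the common square of $uv$.

  \emph{The chain.} Dilate by $\rho=100E$. Call the dilated squares of $S$
  \emph{faces}, and orient their unit cells as in the spheres. Color each face
  as a checkerboard. In each common face choose one central white cell, the
  \emph{prize}. Let $c$ have coefficient $-1$ on the black cells and the prizes,
  and $0$ elsewhere. Let $A$ be the number of black cells, so that
  $\norm{c}=A+E$.

  Call $\xi\in\{0,1\}^V$ \emph{admissible} if $\xi_u+\xi_v\in\{0,1\}$ in $\Gamma$
  for every edge $uv$. Let $\nu(\xi)$ be the number of edges with
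  $\xi_u+\xi_v=1$. We claim that
  \begin{equation}\label{eq:hard}
    \opt=A+E-2\max_{\xi\text{ admissible}}\nu(\xi).
  \end{equation}
  For $\Z_2$ this maximum is the size of a maximum cut. For the other groups it
  is three times the independence number. Adding $\sum_u\xi_uS_u$ to $c$ proves
  the inequality $\le$ in \eqref{eq:hard}.

  \emph{The lower bound.} Let $c+z$ be optimal, where $z$ is a cycle. For
  $t\in\Gamma$ put
  \[
  \alpha(t)=\abs{t}-\abs{t-1}\in[-1,1],\qquad
  \theta(t)=\tfrac12(\abs{t}+\abs{t-1}-1).
  \]
  Then $\theta=0$ on $\{0,1\}$ and $\theta\ge1/2$ elsewhere. A cell of $S$ on
  which $z$ has the value $t$ contributes $\frac12+\theta(t)\pm\frac12\alpha(t)$
  to $\norm{c+z}$, with the plus sign for white cells. A prize contributes a
  further $-\alpha(t)$.

  A \emph{jump} is a unit edge between two cells of the same face on which $z$
  has different values. Divide each face into $2\times2$ squares. In each of
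  them, the sum of the terms $\pm\frac12\alpha$ equals $\frac14$ of the sum of
  the white-minus-black differences of $\alpha$ across its four inner edges. So
  all these terms together are at least $-\frac12$ times the number of jumps.

  Since $z$ is a cycle, every jump lies in a cell outside $S$ on which $z\ne0$.
  Such a cell is not in the $2$-skeleton of the $\rho$-grid. It has at most two
  edges in that skeleton, and only one if the jump does not touch the boundary
  of its face. So these cells pay at least $\frac12$ for each jump, and at
  least $1$ for each jump that does not touch the boundary of its face. Let
  $N_1$ be the number of jumps of the latter kind. Let $N_2$ be the number of
  cells outside $S$, but in the $2$-skeleton of the $\rho$-grid, on which
  $z\ne0$. We have shown that
  \begin{equation}\label{eq:calibration}
    \norm{c+z}\ge A+\sum_{\sigma\subset S}\theta(z(\sigma))+\tfrac12N_1+N_2
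    -\sum_{\sigma\text{ prize}}\alpha(z(\sigma)).
  \end{equation}

  As $\norm{c+z}\le A+E$, it follows that $N_1,N_2\le4E$, and that $z$ takes a
  value outside $\{0,1\}$ on at most $4E$ cells of $S$. Call a horizontal or
  vertical strip of cells in a face $F$ \emph{clean} if it is not one of the
  outermost strips and $z$ is constant on it. In each direction, at most $4E+2$
  strips are not clean. Since horizontal and vertical strips cross, all clean
  strips carry the same value $\bar z(F)$. This value is $0$ or $1$, because
  $\rho>4E$.

  An edge of the $\rho$-grid lies in at most six faces, and
  $6(4E+2)+4E<\rho$. So it contains a unit edge at which all adjacent cells of
  $S$ lie in clean strips and $z$ vanishes on all other adjacent cells.
  Therefore $\bar z$ is a cycle, and $\bar z=\sum_u\xi_uS_u$ with $\xi$
  admissible.

  Suppose that $z$ differs from $\bar z(F)$ at the prize of $F$. Walking from
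  the prize in each of the four directions, we cross a jump before reaching a
  clean strip. These four jumps contribute $2$ to $\frac12N_1$, which is at
  least the difference between the two values of $\alpha$. Hence
  \eqref{eq:calibration} gives
  $\norm{c+z}\ge A-\sum_{uv}\alpha(\xi_u+\xi_v)=A+E-2\nu(\xi)$. This proves
  \eqref{eq:hard}.

  \emph{Other dimensions.} Over $\Z_2$ orientations play no role. We can then
  replace the tube by $I_u\times I_u\times[1,3]$, and the proof works for $d=3$.
  Hardness passes from $(p,d)$ to $(p,d+1)$, because projection does not
  increase the norm. To pass from $(p,d)$ to $(p+1,d+1)$, use the chain
  $c\times[0,k]$. Each of the $k$ layers of a solution is a chain with boundary
  $\partial c$, so the new optimum is at least $k\opt$. On the other hand,
  contracting the box one coordinate at a time gives a chain $y$ with
  $\partial y=x^*-c$ and $\norm{y}\le2dn\norm{c}$. Adding copies of $\pm y$ at
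  the two ends of $x^*\times[0,k]$ shows that the new optimum is at most
  $k\opt+4dn\norm{c}$. For $k>4dn\norm{c}$ it determines $\opt$.
\end{proof}

\section{Discussion}

Relative torsion is the obstruction to total unimodularity, and
Theorem~\ref{thm:hard} shows that exact optimization is hard even in the
simplest complexes of higher codimension. In Euclidean space, however, there is
no comparable obstruction to approximation. Our algorithms are not practical:
the error in Theorem~\ref{thm:main} decays very slowly, and we give no bound on
the size of the table in Section~\ref{sec:euclid} as a function of $\eps$.

Over $\Z$ we have obtained only quasi-polynomial time. The proof of
Theorem~\ref{thm:main} uses the finiteness of $\Gamma$ to bound the number of
labels and the size of a disagreement in Lemma~\ref{lem:disputes}. Over $\Z$,
many parallel sheets can merge into one coarse cell of large multiplicity. Is
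there a polynomial time approximation scheme for integer chains?

Arbitrary weights of bounded ratio pose a similar question, since they need not
be scalable and we do not know how to compute the set $Y$ for them. Finally,
our hardness proof concerns the lattice area $\norm{\cdot}$. It would be
interesting to have its counterpart for Euclidean area.

\end{document}
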